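\documentclass[leqno,a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{enumerate}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Th]{Remark}
\newtheorem{Def}{Definition}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\UT}{\operatorname{UT}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\code}{\mathtt{p}}
\newcommand{\vep}{\varepsilon}

\title{Group substitutions and nilpotent automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
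\maketitle

\begin{abstract}
We prove that every finitely generated virtually nilpotent group, e.g.\ the discrete Heisenberg group, embeds into the automorphism group of a strictly ergodic subshift of polynomial complexity. This answers a question of Cyr, Franks, Kra and Petite and gives the converse of a theorem of Cyr and Kra.
\end{abstract}

\tableofcontents

\section{Introduction}

In 2018, Cyr, Franks, Kra and Petite \cite{CFKP} raised the following question: is there a subshift $X\subset A^\Z$, with $A$ finite, which admits an embedding
\begin{equation}\label{question}
\UT_3(\Z)\hookrightarrow\Aut(X)\,?
\end{equation}
Here $\UT_d(\Z)$ is the group of upper unitriangular integer $d\times d$ matrices, so that $\UT_3(\Z)$ is the discrete Heisenberg group, and $\Aut(X)$ is the group of homeomorphisms of $X$ commuting with the shift $S$. For shifts of finite type, the question goes back to Kim and Roush \cite{KR}. Many groups are known to act by automorphisms, e.g.\ finite, free and free abelian groups \cite{BLR,KR}. The difficulty with the Heisenberg group comes from the identity $[a^n,b^n]=[a,b]^{n^2}$, which forces the $n^2$-th power of the central generator to be a block code of radius $O(n)$. Distorted automorphisms have since been found by Callard and Salo \cite{CS} but, to the best of our knowledge, \eqref{question} has remained open.

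For minimal subshifts there is a sharper form of the problem, because of the following restriction ($p_X(n)$ denotes the number of words of length $n$ in $X$).

\begin{Th}[\cite{CK}]\label{ck}
Let $X$ be a minimal subshift of polynomial complexity, that is, $p_X(n)=O(n^C)$ for some $C$. Then every finitely generated torsion-free subgroup of $\Aut(X)$ is virtually nilpotent.
\end{Th}

As far as we know, all finitely generated groups of automorphisms of minimal subshifts found so far are virtually abelian, cf.\ \cite{DDMP1,DDMP2}. The purpose of this paper is to show that, nevertheless, Theorem~\ref{ck} is the only restriction: \emph{every finitely generated virtually nilpotent group embeds into $\Aut(X)$ for some minimal, uniquely ergodic subshift $X$ of polynomial complexity.}

We take our plan from the work of Ferenczi, Ku\l aga-Przymus, Lema\'nczyk and Mauduit \cite{FKLM} on M\"obius disjointness. There, a bijective substitution is covered by a \emph{group substitution} over a finite group. The result is a Morse system, i.e.\ a group extension of an odometer, whose centralizer is generated by the shift and the right translations. This model has a topological defect, as its cocycle is discontinuous. The defect is repaired by an almost 1-1 extension, which changes nothing measure-theoretically.\footnote{The arithmetic part of \cite{FKLM} plays no role here.}

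We use a group substitution over an \emph{infinite} virtually nilpotent group $G$. It defines a Morse system $Z$, on which $G$ acts freely by right translations $\tau_u$. This time the defect is that $Z$ has an infinite alphabet. We repair it by an almost everywhere 1-1 extension which is a subshift, and to which each $\tau_u$ lifts as a block code, see Figure~\ref{fig1}.

\begin{figure}[h]
\centering
\begin{tikzpicture}[every text node part/.style={align=center}]
\node (Y) at (0,0) {subshift $Y$\\ finite alphabet\\ block codes $\phi_u$};
\node (Z) at (5.4,0) {Morse system $Z$\\ profinite alphabet $\hG$\\ right translations $\tau_u$};
\node (O) at (10,0) {odometer\\ $\Z_q$};
\draw[->] (Y) -- node[above]{$\Pi$} node[below]{\small a.e.\ 1-1} (Z);
\draw[->] (Z) -- (O);
\end{tikzpicture}
\caption{The systems used in the proof. The required minimal subshift is the support of the unique invariant measure on $Y$.}
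\label{fig1}
\end{figure}

The extension is built with two tools. The first is the hierarchical self-simulation of cellular automata, due to G\'acs \cite{Ga}; see also \cite{DRS} and, for automorphisms of subshifts, \cite{Ho}. Computations are made reversible by recording their history, as in \cite{Be}.

The second tool adapts self-simulation to a ``time'' which is the group $G$ rather than $\Z$. A configuration must now depend only on an element $g\in G$, and not on the word in the generators leading to it. We attach a computation to every point $\gamma$ of a net in $G$, and let the number of steps it has performed at time $g$ depend only on the distance from $g$ to $\gamma$. When $g$ comes within reach of a new point of the net, some other computation has already finished and supplies the input. The nets used at different places are arbitrary, so the Morse sequence can move them. This is what yields minimality.

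Sections~\ref{se2} and~\ref{se3} contain preparations, and the extension is constructed in Section~\ref{se4}. In Section~\ref{se5}, we obtain:
\begin{itemize}
\item the embedding theorem, and in particular a positive answer to \eqref{question},
\item a characterization of the finitely generated torsion-free groups of automorphisms of minimal subshifts of polynomial complexity,
\item distorted automorphisms of minimal subshifts of zero entropy.
\end{itemize}
In Section~\ref{se6}, we use the description of centralizers of group substitutions to bound the whole automorphism group of our examples, and we compare them with earlier constructions.

\section{Basic tools}\label{se2}

\subsection{Subshifts}
Intervals are intervals of integers. Recall that a subshift is uniquely ergodic if and only if the frequency of each word in its words of length $n$ converges uniformly as $n\to\infty$. It is \emph{strictly ergodic} if it is also minimal.

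\begin{Lemma}\label{support}
If $Y$ is a uniquely ergodic subshift then the support $X$ of its invariant measure is strictly ergodic and is preserved by $\Aut(Y)$.
\end{Lemma}
\begin{proof}
Each nonempty closed invariant set carries an invariant measure, so it contains $X$. Automorphisms preserve the unique invariant measure, hence also its support.
\end{proof}

\subsection{Nilpotent groups}
Let $d\geq2$, $U:=\UT_d(\Z)$, and let $F$ be a finite group. Throughout,
$$
G:=U\wr F=U^F\rtimes F,
$$
with unit $e$. We write the elements of $G$ as $g=((h_f)_{f\in F},\sigma)$.

\begin{Remark}\label{embed}
Every finitely generated virtually nilpotent group $H$ embeds into such a group $G$. This follows from three classical facts \cite{KM}. First, $H$ has a torsion-free nilpotent normal subgroup $H_0$ of finite index. Second, a finitely generated torsion-free nilpotent group embeds into some $\UT_d(\Z)$. Third, $H$ embeds into $H_0\wr(H/H_0)$.
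\end{Remark}

For $h\in U$, let $\nu(h)$ be the least integer $\nu\geq0$ with $|h_{ij}|\leq\nu^{j-i}$ for all $i<j$. Set
$$
|g|:=\max_{f\in F}\max\{\nu(h_f),\nu(h_f^{-1})\}.
$$
For an integer $R\geq1$, define the following subsets of $G$ (the conditions are imposed for all $f$ and all $i<j$):
\begin{align*}
\Lambda(R)&:=\{g:\sigma=1,\ R^{j-i}\text{ divides }(h_f)_{ij}\},\\
N(R)&:=\{g:\sigma=1,\ R^{d}\text{ divides }(h_f)_{ij}\},\\
D(R)&:=\{g:0\leq(h_f)_{ij}<R^{j-i}\}.
\end{align*}
By a coset of $\Lambda(R)$ we always mean a set $\Lambda(R)g$.

\begin{Lemma}\label{geom}
There is a constant $M=M(G)$ such that, for all $R\geq1$:
\begin{enumerate}[(i)]
\item $|gg'|\leq|g|+|g'|$ and $|g^{-1}|=|g|$; the finite set $\{g:|g|\leq1\}$ generates $G$;
\item $\Lambda(R)$ is a subgroup, each of its cosets meets $D(R)$ in exactly one point, and $|g|\leq2R$ for $g\in D(R)$;
\item each coset of $\Lambda(R)$ contains at most $M$ elements $v$ with $|v|\leq6R$;
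\item $N(R)$ is a normal subgroup of index at most $|F|R^{d^3|F|}$, and $\Lambda(R^d)\subset N(R)\subset\Lambda(R)$.
\end{enumerate}
Products, inverses, $|g|$, the representative in (ii) and the elements in (iii) can be computed in time polynomial in the binary length of $R$ and of the arguments.
\end{Lemma}
\begin{proof}
We have $|(hh')_{ij}|\leq\sum_{a=0}^{j-i}\nu(h)^a\nu(h')^{j-i-a}$, so $\nu(hh')\leq\nu(h)+\nu(h')$. The group $F$ only permutes coordinates, and $G$ is generated by $F$ and the elementary matrices. This gives (i).

The entry $(h^{-1})_{ij}$ is a signed sum of $2^{j-i-1}$ products of entries of $h$, one for each chain $i<\dots<j$. Hence $\nu(h^{-1})\leq2\nu(h)$, which gives the bound in (ii). The map $\delta_R$ multiplying the entry $(i,j)$ by $R^{j-i}$ is an endomorphism of $U$, and $\Lambda(R)=\delta_R(U)^F$. Left multiplication by an elementary matrix from $\delta_R(U)$ adds any chosen multiple of $R^{j-i}$ to $h_{ij}$, and otherwise changes only entries farther from the diagonal. So we reach $D(R)$ by reducing the entries in the order of increasing $j-i$. If $\lambda\in\delta_R(U)$ and $\lambda_{ij}\neq0$ with $j-i>0$ minimal, then $(\lambda h)_{ij}=h_{ij}+\lambda_{ij}$. This proves uniqueness.

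In (iii), write $v=\lambda v_0$ with $\lambda\in\Lambda(R)$ and $v_0\in D(R)$. Then $|\lambda|\leq8R$, so each coordinate of $\lambda$ is the $\delta_R$-image of a matrix with entries bounded by $8^d$. Assertion (iv) is clear. Each computation listed takes boundedly many arithmetic operations and integer roots.
\end{proof}

\subsection{A universal cellular automaton}
We call the elements of $\{0,1\}^3$ \emph{input letters}, with components indexed by $-1,0,1$. The elements of a disjoint copy of $\{0,1\}^{3M}$ are \emph{output letters}. The symbol $\square$ is the blank, and we identify $(\square,\square,\square)$ with $\square$. We use the universal Turing machine in the following standard form.

\begin{Lemma}\label{univ}
There are a finite alphabet $W$, containing $\{0,1,\square\}^3$ and the output letters, and a cellular automaton $\cU$ on $W^\Z$ of radius one which fixes the blank configuration, with the following property. Let $\cP$ be a polynomial-time algorithm which maps each word in input letters to a word of the same length in output letters. Then there are a binary word $\code$ and a polynomial $P$ such that
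$$
\cU^t(y)=\cP(y)\quad\text{for all }t\geq P(b),
$$
whenever $y$ is an input word of length $b$ whose component $0$ begins with $\code$. Here both words are placed on $[0,b)$ and surrounded by blanks.
\end{Lemma}
\begin{proof}
Take a one-tape universal machine with polynomial slowdown (see e.g.\ \cite{AB}) which reads a self-delimiting program $\code$ from the beginning of component $0$, and write it as a cellular automaton. In its first step, the automaton turns input letters into working letters and creates the head at the left end of the word. At the end, the head clears the working space, writes the output and disappears. Configurations made of output letters and blanks are left unchanged.
\end{proof}

\section{Basic objects}\label{se3}

\subsection{Group substitutions and Morse systems}
Fix a block $B=(\beta_0,\dots,\beta_{q-1})$ over $G$ whose entries generate $G$ and satisfy $\beta_0=\beta_1=\beta_{q-1}=e$. Consider the group substitution
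$$
\theta(g):=B\circ g=(\beta_0g,\dots,\beta_{q-1}g).
$$
Its two-sided fixed point, the \emph{Morse sequence} $m\colon\Z\to G$, is defined by $m(-1)=m(0)=e$ and $m(qi+a)=\beta_am(i)$ for $0\leq a<q$. By induction,
\begin{equation}\label{morse}
m(q^si+a)=m(a)\,m(i)\qquad(s\geq0,\ i\in\Z,\ 0\leq a<q^s).
\end{equation}

\begin{Lemma}\label{freq}
Let $N$ be a normal subgroup of finite index and let $\xi\in(G/N)^3$. The proportion of those $I$ in an interval of length $n$ for which
$$
(m(I-1)g,\ m(I)g,\ m(I+1)g)\equiv\xi \pmod N
$$
converges as $n\to\infty$, uniformly in the interval and in $g\in G$, to a limit independent of both.
\end{Lemma}
\begin{proof}
Fix $s\geq1$. If $I=q^sI'+a$ with $0<a<q^s-1$ then, by \eqref{morse}, the triple is determined by $a$ and $m(I')g$. Let $I'=q^{s'}I''+a'$, with $a'$ uniformly distributed in $[0,q^{s'})$. Then $m(I')g=m(a')m(I'')g$, and $m(a')$ is a product of $s'$ independent, uniformly chosen entries of $B$. These entries generate $G$ and include $e$, so the law of $m(a')$ on $G/N$ tends to the uniform one as $s'\to\infty$. Hence, for all long enough intervals and all $g$, the proportion is within $3q^{-s}$ of a number depending only on $s$ and $\xi$. Now let $s\to\infty$.
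\end{proof}

We work at the following scales:
$$
T_k:=q^{2^k},\qquad L_k:=T_k^4,\qquad R_k:=T_k^{16},\qquad Q_k:=6R_{k-1}=6T_k^8.
$$
Put $\Lambda_k:=\Lambda(R_k)$ and $N_k:=N(R_k)$. Both sequences of subgroups decrease and have trivial intersection. Since $q\geq3$, we have
\begin{equation}\label{scales}
L_k+T_k(3T_k+1)\leq2L_k\leq R_k/Q_k,\qquad Q_k\leq R_k.
\end{equation}
Let $\hG:=\varprojlim G/N_k\supset G$, and let $\Z_q:=\varprojlim\Z/q^s\Z$ be the $q$-adic odometer.

\begin{Def}
The \emph{Morse system} $Z$ is the closure in $\Z_q\times\hG^\Z$ of the points
$$
z_{i,g}:=\big(i,\ (m(i+n)g)_{n\in\Z}\big),\qquad i\in\Z,\ g\in G.
$$
The map $S$ acts on $Z$ by adding $1$ to the first coordinate and shifting the second. For $u\in\hG$, the \emph{right translation} $\tau_u$ multiplies all terms of the second coordinate by $u$ on the right.
\end{Def}

\begin{Remark}\label{free}
The maps $\tau_u$ commute with $S$, and $S^n\tau_u$ has no fixed point unless $n=0$ and $u=e$.
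\end{Remark}

\subsection{Clocks and arrays}
We refer to the elements of $G$ as \emph{times}. At level $k$, integers $i$ are called \emph{sites}, and the interval $[IL_k,(I+1)L_k)$ is \emph{cell} $I$. Cell $I$ of level $k$ will represent site $I$ of level $k+1$.

\begin{Def}
The \emph{net} of cell $I$ and its \emph{clock} at time $g$ are
$$
\cN_k(I):=m(I)^{-1}\Lambda_k,\qquad\omega_k(I,g):=\Lambda_km(I)g.
$$
\end{Def}
Thus the clock is the set of positions of $g$ relative to the points of the net:
\begin{equation}\label{clock}
\omega_k(I,g)=\{\gamma^{-1}g:\gamma\in\cN_k(I)\},\qquad\omega_k(I,gu)=\omega_k(I,g)u.
\end{equation}
For a triple $(\omega_{-1},\omega_0,\omega_1)$ of cosets of $\Lambda_k$, let $\cL(\omega_{-1},\omega_0,\omega_1)$ be the lexicographically ordered list of all pairs
$$
(j,v)\quad\text{with}\quad j\in\{-1,0,1\},\quad v\in\omega_j,\quad|v|\leq6R_k.
$$
It has at most $3M$ items. The items with $|v|\leq3R_k$ are called \emph{labels}.

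\begin{Def}
A \emph{symbol of level $k$} consists of the following fields, in this order:
\begin{enumerate}[(1)]
\item a \emph{header} of $2^k$ bits;
\item an \emph{address} $a\in[0,L_k)$;
\item a coset of $\Lambda_{k-1}$, the \emph{lower clock};
\item three cosets $\omega_{-1},\omega_0,\omega_1$ of $\Lambda_k$, the \emph{clocks};
\item for each label $(j,v)$ of these clocks, a \emph{letter} from $W\times W$.
\end{enumerate}
We store cosets by their representatives from Lemma~\ref{geom} (ii), and letters in the order of their labels. After padding, a symbol is a binary word of length $b_k:=\kappa2^k$, where $\kappa$ is a constant depending only on $G$, $q$ and $W$.
\end{Def}

The next definition involves a binary word $\code$, which will be chosen in Section~\ref{rule}.

\begin{Def}
An \emph{array of level $k$} assigns a symbol $c(i,g)$ of level $k$ to each $(i,g)\in\Z\times G$, subject to the following conditions. The header is $\code$ followed by zeros, the address is $i\bmod L_k$, the lower clock is $\omega_{k-1}(i,g)$, and
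$$
\omega_j=\omega_k(\lfloor i/L_k\rfloor+j,g)\quad\text{for }j=-1,0,1.
$$
The sequence $c(\cdot,g)$ is the \emph{row} at time $g$. The array all of whose letters are blank is called \emph{empty}.
\end{Def}
Two arrays of the same level can differ only in their letters.

\subsection{Runs}
Fix $k$ and write $T,L,R,Q$ for $T_k,L_k,R_k,Q_k$. Suppose that $b:=b_{k+1}\leq T$. A triple $y=(y_{-1},y_0,y_1)$ of symbols of level $k+1$ may be viewed as a word of length $b$ in input letters.

\begin{Def}
The \emph{run} of $y$ is the following sequence $(\rho_t)_{t\geq0}$ in $(W\times W)^\Z$. We call the two coordinates the \emph{work track} and the \emph{history track}.
\begin{itemize}
\item In $\rho_0$, for $j=-1,0,1$, component $j$ of the work track carries $y_j$ on $[jL,jL+b)$. Everything else is blank.
\item In each of the first $L$ steps, component $j$ is translated by $-j$. The work track then carries the input word $y$ on $[0,b)$.
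\item There follow $T$ rounds of $3T+1$ steps each. In the first step of a round, on the interval $J:=[-T,2T)$, the work track is copied to the history track and is then replaced by its image under $\cU$. In each of the other $3T$ steps, the history track moves one place to the right.
\item Afterwards, nothing changes.
\end{itemize}
\end{Def}

Set $\Sigma(t):=[-T,4T^2)\cup[t-L,t-L+T)\cup[L-t,L-t+T)$.

\begin{Lemma}\label{runs}
\begin{enumerate}[(i)]
\item $\rho_t$ is blank outside $[-L,2L)\cap\Sigma(t)$.
\item For $t\geq2L$, the work track of $\rho_t$ is $\cU^T(y)$.
\item For $|t'-t|\leq1$, the letter $\rho_{t'}[x]$ is a function of $k,t,t',x$ and of the three letters $\rho_t[x-1],\rho_t[x],\rho_t[x+1]$. This function does not involve $y$, gives a blank on three blanks, and is computable in polynomial time.
\end{enumerate}
\end{Lemma}
\begin{proof}
For $s\leq T$, the configuration $\cU^s(y)$ is blank outside $[-s,b+s)\subset J$. The history track is blank outside $[-T,2T+3T^2)\subset[-T,4T^2)$. This gives (i), and also (ii) by \eqref{scales}.

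Translations, their inverses and $\cU$ have radius one, so for (iii) we only have to invert the first step of a round. Since $J$ has length $3T$, the history track is blank on $J$ before that step. The inverse therefore consists in moving the history letter to the work track at each place of $J$, leaving a blank behind.
\end{proof}

\section{Lifting right translations to a subshift}\label{se4}

\subsection{The local rule}\label{rule}
For $|v|\leq3R$, define the \emph{progress}
$$
t(v):=\Big\lfloor\frac{3R-|v|}{Q}\Big\rfloor .
$$
The intended meaning of the letter with label $(j,v)$, at a site of cell $I$ and at time $g$, is this. It belongs to a run attached to cell $I+j$ and to the point $gv^{-1}$ of the net of that cell, and this run has made $t(v)$ steps.

Let $|u|\leq Q$ and let $y_{-1},y_0,y_1$ be symbols of level $k$. Denote by $a$ and $\omega_{-1},\omega_0,\omega_1$ the address and the clocks of $y_0$. We define a symbol $E_k(u;y_{-1},y_0,y_1)$ of level $k$. It has the header and the address of $y_0$, and its four cosets are those of $y_0$ multiplied by $u$ on the right. To define its letter with label $(j,v')$, put $v:=v'u^{-1}\in\omega_j$ and distinguish two cases.

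\begin{enumerate}[(A)]
\item $|v|\leq3R$ (\emph{the run continues}). By Lemma~\ref{geom} (i), $|t(v')-t(v)|\leq1$. Take the letters with label $(j,v)$ from $y_{-1},y_0,y_1$, except that in $y_{-1}$ we use the label $(j+1,v)$ if $a=0$, and in $y_1$ we use the label $(j-1,v)$ if $a=L-1$. An absent label counts as a blank letter. Apply to these three letters the function from Lemma~\ref{runs} (iii), with $t=t(v)$, $t'=t(v')$ and $x=a-jL$.

\item $|v|>3R$ (\emph{the run is born}). Let $v_0$ be the element of $\omega_0\cap D(R)$, and look at the work coordinate of the letter of $y_0$ with label $(0,v_0)$. If it is not an output letter, the new letter is blank. Otherwise, note that $|vv_0^{-1}|\leq3R+Q+2R\leq6R$, so $(j,vv_0^{-1})$ is an item of the list $\cL(\omega_{-1}v_0^{-1},\omega_0v_0^{-1},\omega_1v_0^{-1})$. Read the bit of the output letter whose number is the position of this item. The new letter has this bit in component $-j$ of its work coordinate and is otherwise blank.
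\end{enumerate}

On ill-formed arguments, $E_k$ returns a fixed default value. These instructions make sense for every $k\geq1$ and do not refer to $\code$. By Lemmas~\ref{geom} and~\ref{runs}, a single algorithm computes all the $E_k$ in time polynomial in $2^k$.

\begin{Def}
An array $c$ of level $k$ is \emph{deterministic} if
$$
c(i,gu)=E_k\big(u;c(i-1,g),c(i,g),c(i+1,g)\big)
$$
for all $i\in\Z$, $g\in G$ and $|u|\leq Q_k$.
\end{Def}
By \eqref{clock}, and since both (A) and (B) turn blanks into blanks, the empty array is deterministic.

Consider now the following algorithm $\cP$. Its input is a triple $y=(y_{-1},y_0,y_1)$ of symbols of level $k+1$, where $k$ is recovered from the length. It reads their lower clocks $\omega'_{-1},\omega'_0,\omega'_1$, which are cosets of $\Lambda_k$. For each item $(j,w)$ of $\cL(\omega'_{-1},\omega'_0,\omega'_1)$, it writes the symbol
\begin{equation}\label{output}
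E_{k+1}(w^{-1};y_{-1},y_0,y_1)
\end{equation}
on the output component whose number is the position of this item. This is legitimate because $|w^{-1}|\leq6R_k=Q_{k+1}$. Unused components, and all components when the input is ill-formed, are filled with zeros.

The algorithm $\cP$ works in polynomial time. Let $\code$ and $P$ be given for it by Lemma~\ref{univ}, and fix $k_0\geq1$ such that, for all $k\geq k_0$,
\begin{equation}\label{k0}
\code\text{ has at most }2^k\text{ bits},\qquad b_{k+1}\leq T_k,\qquad P(b_{k+1})\leq T_k.
\end{equation}
This is possible because $b_{k+1}=\kappa2^{k+1}$, whereas $T_k=q^{2^k}$.

\begin{Remark}
There is no circularity. The choices were made in the order $M$; $W$ and $\cU$; $\kappa$; the rules $E_k$; $\cP$; $\code$; $k_0$. The rules merely copy the header, whatever it contains.
\end{Remark}

\subsection{The hierarchy of arrays}
Let $k\geq k_0$ and let $c'$ be an array of level $k+1$. For $I\in\Z$ and $\gamma\in\cN_k(I)$, let $\rho^{I,\gamma}$ be the run of
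$$
\big(c'(I-1,\gamma),\ c'(I,\gamma),\ c'(I+1,\gamma)\big).
$$

\begin{Def}
$\Phi_k(c')$ is the array of level $k$ whose letter with label $(j,v)$, at site $i=IL+a$ (where $0\leq a<L$) and at time $g$, is
\begin{equation}\label{enc}
\rho^{I+j,\,gv^{-1}}_{t(v)}[a-jL].
\end{equation}
\end{Def}
Note that $gv^{-1}\in\cN_k(I+j)$ by \eqref{clock}. By Lemma~\ref{runs} (i), at any time $g$ with $|\gamma^{-1}g|\leq3R$, the whole non-blank part of the current configuration of $\rho^{I,\gamma}$ is stored in the cells $I-1$, $I$, $I+1$.

\begin{Prop}\label{step}
If $c'$ is deterministic then so is $c:=\Phi_k(c')$.
\end{Prop}
\begin{proof}
Fix $i=IL+a$, $g\in G$ and $|u|\leq Q$. By \eqref{clock}, the rule gives the correct values for the first four fields of $c(i,gu)$. Let $(j,v')$ be a label of $c(i,gu)$, and put $v=v'u^{-1}$ and
$$
\gamma:=gu\,v'^{-1}=gv^{-1}.
$$
We must show that the rule produces $\rho^{I+j,\gamma}_{t(v')}[a-jL]$.

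Suppose that $|v|\leq3R$. By \eqref{enc} and Lemma~\ref{runs} (i), the three letters selected in (A) are the letters of $\rho^{I+j,\gamma}_{t(v)}$ at the places $x-1,x,x+1$, where $x=a-jL$. The claim follows from Lemma~\ref{runs} (iii).

Suppose that $|v|>3R$. Then $|v'|>3R-Q$, so $t(v')=0$. By the definition of a run, the letter $\rho^{I+j,\gamma}_0[a-jL]$ is blank if $a\geq b_{k+1}$. Otherwise it carries bit number $a$ of $c'(I,\gamma)$ in component $-j$, and nothing else.

Let $v_0$ be as in (B), and put $\gamma_0:=gv_0^{-1}\in\cN_k(I)$. Since $|v_0|\leq2R$, we get $t(v_0)\geq\lfloor R/Q\rfloor\geq2L$ from \eqref{scales}. Let $y$ be the triple $(c'(I+j',\gamma_0))_{j'=-1,0,1}$. Its middle symbol begins with $\code$. So, by Lemma~\ref{runs} (ii), Lemma~\ref{univ} and \eqref{k0}, the work track of $\rho^{I,\gamma_0}_{t(v_0)}$ is $\cP(y)$, placed on $[0,b_{k+1})$.

If $a\geq b_{k+1}$, then (B) reads a blank and returns a blank, as required. Let $a<b_{k+1}$. The lower clocks of $y$ are $\omega_k(I+j',\gamma_0)=\omega_{j'}v_0^{-1}$, so (B) uses the same list as $\cP$. It therefore reads bit number $a$ of the symbol \eqref{output} with $w=vv_0^{-1}$. Since $c'$ is deterministic, that symbol equals
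$$
c'(I,\gamma_0w^{-1})=c'(I,gv^{-1})=c'(I,\gamma).\qedhere
$$
\end{proof}

\begin{Cor}\label{hier}
There are deterministic arrays $c_k$ of level $k$, for all $k\geq k_0$, such that $c_k=\Phi_k(c_{k+1})$.
\end{Cor}
\begin{proof}
For $K>k_0$, start from the empty array of level $K$ and apply $\Phi_{K-1},\dots,\Phi_{k_0}$ in turn. By Proposition~\ref{step}, this gives deterministic arrays of all levels from $k_0$ to $K$. There are finitely many symbols of each level, so along a subsequence of $K\to\infty$ every entry at every level stabilizes. Each of the required relations involves finitely many entries, hence it passes to the limit.
\end{proof}

From now on, we fix such arrays and write $c:=c_{k_0}$. Let $Y$ be the closure of
$$
\{S^ic(\cdot,g):i\in\Z,\ g\in G\}.
$$
This is a subshift over the finite alphabet of symbols of level $k_0$.

\begin{Lemma}\label{action}
For each $u\in G$, there is a unique $\phi_u\in\Aut(Y)$ with $\phi_u(c(\cdot,g))=c(\cdot,gu)$ for all $g\in G$. Moreover, $\phi_{uu'}=\phi_{u'}\circ\phi_u$.
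\end{Lemma}
\begin{proof}
For $|u|\leq1$, the block code given by $E_{k_0}(u;\cdot)$ maps $c(\cdot,g)$ to $c(\cdot,gu)$. Such elements generate $G$, so by composition we get a block code with this property for every $u$. The shifts of the rows are dense in $Y$. Hence this code maps $Y$ into itself and is unique on $Y$, and the formula for $\phi_{uu'}$ follows. In particular, $\phi_{u^{-1}}$ is the inverse of $\phi_u$.
\end{proof}

\subsection{Complexity and unique ergodicity}
Put $\ell_{k_0}:=1$ and $\ell_{k+1}:=\ell_kL_k$. These numbers are powers of $q$. By the \emph{$k$-block number $i$ at time $g$} we mean the restriction of the row $c(\cdot,g)$ to $[i\ell_k,(i+1)\ell_k)$.

\begin{Lemma}\label{blocks}
Let $k\geq k_0$. The $k$-block number $i$ at time $g$ is a function, independent of $i$ and $g$, of the data
\begin{equation}\label{data}
c_k(i+n,g)\quad\text{and}\quad m(i+n)g\bmod N_{k-1},\qquad-4\leq n\leq4.
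\end{equation}
\end{Lemma}
\begin{proof}
For $k_0\leq l\leq k$, put $n_l:=\ell_k/\ell_l$ and $K_l:=[in_l-3,(i+1)n_l+3)$. We show by downward induction on $l$ that \eqref{data} determines $c_l(i',gu)$ for all $i'\in K_l$ and $|u|\leq Q_l$, with sites counted from $in_l$. The case $l=k_0$ gives the lemma. For $l=k$, the claim holds because $c_k$ is deterministic.

Let $l<k$. Any $i'\in K_l$ has the form $n_l(i+n)+a$ with $|n|\leq3$ and $0\leq a<n_l$. So, by \eqref{morse} and the normality of $N_{k-1}$, the data determine $m(i')g\bmod N_{k-1}$. The same holds for the sites of $K_{l+1}$.

Now let $i'\in K_l$ lie in cell $I$. Then $[I-2,I+2]\subset K_{l+1}$. The address of $i'$ is known, since $L_l$ divides $n_l$. As $N_{k-1}\subset\Lambda_l\subset\Lambda_{l-1}$, all four cosets in $c_l(i',gu)$ are determined as well. By \eqref{enc}, the letters then depend only on the symbols $c_{l+1}(I',guv^{-1})$ with $|I'-I|\leq2$ and $|v|\leq3R_l$. These are determined by the induction hypothesis, because $|uv^{-1}|\leq Q_l+3R_l\leq Q_{l+1}$.
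\end{proof}

\begin{Prop}\label{complexity}
$Y$ has polynomial complexity.
\end{Prop}
\begin{proof}
Let $n$ be large and choose $k$ with $\ell_{k-1}<n\leq\ell_k$. Then $n>L_{k-2}=q^{2^k}$. A word of length $n$ lies within two consecutive $k$-blocks of some row. By Lemma~\ref{blocks},
$$
p_Y(n)\leq\ell_k\big(2^{b_k}\,[G:N_{k-1}]\big)^{10}.
$$
Each of the numbers $\ell_k$, $2^{b_k}$ and $[G:N_{k-1}]$ is at most $(q^{2^k})^C\leq n^C$, with $C$ independent of $k$.
\end{proof}

The next lemma says that almost all of a row is dictated by the Morse sequence. Write
$$
\xi_k(I,g):=(m(I-1)g,\ m(I)g,\ m(I+1)g)\bmod N_k .
$$

\begin{Lemma}\label{quiet}
There are numbers $\vep_k\to0$ with the following property. To each $\xi\in(G/N_k)^3$ one can assign a concatenation $V_k(\xi)$ of $L_k$ pieces of length $\ell_k$, each of which is either a word or a hole, such that:
\begin{enumerate}[(i)]
\item at most $\vep_kL_k$ pieces are holes;
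\item for all $I$ and $g$, the $(k+1)$-block number $I$ at time $g$ agrees with $V_k(\xi_k(I,g))$ outside the holes.
\end{enumerate}
\end{Lemma}
\begin{proof}
The triple $\xi_k(I,g)$ determines the three clocks, and hence the labels, in cell $I$ of $c_k(\cdot,g)$. Call an address $a$ \emph{quiet} if $[a-4,a+4]$ is contained in $[0,L_k)$ and misses $jL_k+\Sigma(t(v))$ for every label $(j,v)$. There are at most $3M$ labels, and each set $\Sigma(t)$ is a union of three intervals of length at most $5T_k^2$. So the proportion of addresses which are not quiet is at most
$$
\vep_k:=\big(8+9M(5T_k^2+8)\big)/T_k^4 .
$$
We make the corresponding pieces holes.

Let $a$ be quiet, $i=IL_k+a$ and $|n|\leq4$. By Lemma~\ref{runs} (i), all letters of $c_k(i+n,g)$ are blank. Moreover, $m(i+n)g=m(a+n)m(I)g$ by \eqref{morse}. Thus the data \eqref{data} are determined by $a$ and $\xi_k(I,g)$, and Lemma~\ref{blocks} applies.
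\end{proof}

\begin{Prop}\label{ue}
$Y$ is uniquely ergodic.
\end{Prop}
\begin{proof}
Fix a word $w$ of length $n$, and fix $k$. Let $f(\xi)$ be the number of occurrences of $w$ inside single pieces of $V_k(\xi)$, divided by $\ell_{k+1}$. The proportion of places in the $(k+1)$-block number $I$ at time $g$ at which an occurrence of $w$ starts differs from $f(\xi_k(I,g))$ by at most $\vep_k+n/\ell_k$.

By Lemma~\ref{freq}, the averages of $f(\xi_k(I,g))$ over long intervals of $I$ converge to a constant, uniformly in the interval and in $g$. So the frequencies of $w$ in all sufficiently long segments of all rows lie within $2(\vep_k+n/\ell_k)$ of that constant. This bound tends to zero as $k\to\infty$, and every word of $Y$ is a segment of a row.
\end{proof}

We denote the invariant measure by $\mu$.

\subsection{The factor map onto the Morse system}

\begin{Lemma}\label{decode}
For each $k\geq k_0$, there is $r$ such that the restriction of $c(\cdot,g)$ to $[i-r,i+r]$ determines $i\bmod\ell_k$ and $c_k(\lfloor i/\ell_k\rfloor,g)$, for all $i$ and $g$.
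\end{Lemma}
\begin{proof}
This is trivial for $k=k_0$. Assume it for $k$. The address in $c_k(\lfloor i/\ell_k\rfloor,g)$ gives $i\bmod\ell_{k+1}$. Put $I=\lfloor i/\ell_{k+1}\rfloor$. From a larger window, we recover the cells $I-1$, $I$, $I+1$ of $c_k(\cdot,g)$.

Let $v_0$ be the element of $\omega_k(I,g)\cap D(R_k)$ and let $\gamma_0=gv_0^{-1}$. These three cells contain the configuration $\rho^{I,\gamma_0}_{t(v_0)}$. By Lemma~\ref{runs} (iii), we can go back to $\rho^{I,\gamma_0}_0$ and read off $c_{k+1}(I+j,\gamma_0)$ for $j=-1,0,1$. Since $|v_0|\leq Q_{k+1}$, applying $E_{k+1}(v_0;\cdot)$ yields $c_{k+1}(I,g)$.
\end{proof}

\begin{Prop}\label{factor}
The map $S^ic(\cdot,g)\mapsto z_{i,g}$ extends to a continuous surjection $\Pi\colon Y\to Z$ such that
$$
\Pi\circ S=S\circ\Pi,\qquad\Pi\circ\phi_u=\tau_u\circ\Pi\quad(u\in G).
$$
Moreover, $\Pi$ is one-to-one on a set of full $\mu$-measure.
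\end{Prop}
\begin{proof}
Fix $l$, and take $k$ so large that $\Lambda_{k-1}\subset N_l$, see Lemma~\ref{geom} (iv). Write $i=I\ell_k+a$ with $0\leq a<\ell_k$. By Lemma~\ref{decode}, a window of fixed size around $i$ determines $a$ and the lower clock $\Lambda_{k-1}m(I)g$. Hence it determines $m(i)g=m(a)m(I)g$ modulo $N_l$. Since $l$ and $k$ can be taken arbitrarily large, the map is well defined and uniformly continuous. It therefore extends to $Y$, and the extension is onto by compactness. The two identities hold on a dense set, hence everywhere.

Now let $y=S^ic(\cdot,g)$ and $i=I\ell_{k+1}+a$ with $0\leq a<\ell_{k+1}$. We have $m(I')=m(I'\ell_{k+1})$ for every $I'$. So $a$ and $\xi_k(I,g)$ are values at $\Pi(y)$ of locally constant functions on $Z$, and in this way they are defined for all $y\in Y$. Let $H_k$ be the clopen set of those $y$ for which $a$ falls into a hole of $V_k(\xi_k(I,g))$.

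By Lemma~\ref{quiet} and unique ergodicity, $\mu(H_k)\leq\vep_k$. Also, $y[0]$ is determined by $\Pi(y)$ when $y\notin H_k$. The set $H:=\bigcap_kH_k$ is a null union of fibers of $\Pi$, and $\Pi$ is one-to-one outside $\bigcup_{n\in\Z}S^nH$.
\end{proof}

\section{Applications}\label{se5}

\subsection{Virtually nilpotent groups}
Let $X\subset Y$ be the support of $\mu$.

\begin{Th}\label{main}
For every finitely generated virtually nilpotent group $H$, there is a strictly ergodic subshift $X$ of polynomial complexity such that $\Aut(X)$ contains a copy of $\Z\times H$, with the factor $\Z$ generated by the shift.
\end{Th}
\begin{proof}
By Remark~\ref{embed}, we may assume that $H=G$. By Proposition~\ref{ue} and Lemma~\ref{support}, the subshift $X$ is strictly ergodic and is preserved by all the $\phi_u$. It has polynomial complexity by Proposition~\ref{complexity}. By Lemma~\ref{action},
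$$
(n,u)\mapsto S^n\phi_{u^{-1}}|_X
$$
is a homomorphism from $\Z\times G$ to $\Aut(X)$. If $S^n\phi_{u^{-1}}$ fixes some $x\in X$ then, by Proposition~\ref{factor}, $S^n\tau_{u^{-1}}$ fixes $\Pi(x)$. Remark~\ref{free} now gives $n=0$ and $u=e$.
\end{proof}

Together with Theorem~\ref{ck}, this yields the following characterization.

\begin{Cor}
A finitely generated torsion-free group embeds into the automorphism group of a minimal subshift of polynomial complexity if and only if it is virtually nilpotent.
\end{Cor}

\subsection{The Heisenberg group and distortion}

\begin{Cor}
The discrete Heisenberg group embeds into the automorphism group of a minimal subshift of zero entropy. In particular, the answer to \eqref{question} is positive.
\end{Cor}

\begin{Cor}\label{dist}
For each $s\geq2$, there are a minimal subshift $X$ of polynomial complexity, a finitely generated subgroup of $\Aut(X)$, and an element $\phi$ of infinite order in this subgroup such that $\phi^{n^s}$ has word length $O(n)$.
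\end{Cor}
\begin{proof}
Apply Theorem~\ref{main} to $\UT_{s+1}(\Z)$, and let $\phi$ correspond to $1+e_{1,s+1}$, where the $e_{ij}$ are the matrix units. The matrix $1+n^se_{1,s+1}$ is an iterated commutator of the $n$-th powers of $1+e_{12},\dots,1+e_{s,s+1}$.
\end{proof}

\begin{Remark}
It is shown in \cite{CFKP} that in zero entropy there is no automorphism of infinite order whose $n$-th power has word length $O(\log n)$. By Corollary~\ref{dist}, the logarithm cannot be replaced there by any positive power of $n$, even for minimal subshifts.
\end{Remark}

\section{The whole automorphism group and other constructions}\label{se6}

\subsection{The centralizer}
Since $X$ is measure-theoretically a Morse system, $\Aut(X)$ can be bounded from above. We need two known facts about measure-theoretic centralizers. They are not used in the proof of Theorem~\ref{main}.
\begin{enumerate}[(a)]
\item (\cite{Me}, see \cite[Proposition 2.2]{FKLM}.) Let $T_\psi(x,h)=(x+1,\psi(x)h)$ be an ergodic extension of an odometer by a compact metric group. Each element of its centralizer has the form $(x,h)\mapsto(x+\alpha,f(x)v(h))$, with $f$ measurable and $v$ a continuous automorphism of the group.
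\item (\cite{LM}, see \cite[Corollary 5.2]{FKLM}.) For an aperiodic primitive group substitution over a finite group, each element of the centralizer is a power of the shift composed with a right translation.
\end{enumerate}

\begin{Prop}\label{whole}
For the subshift $X$ of Section~\ref{se5}, the group $\Aut(X)$ embeds into $\Z\times\hG$. In particular, it is virtually nilpotent.
\end{Prop}
\begin{proof}
For $x\in\Z_q\setminus\{-1\}$, put $\psi(x):=m(a+1)m(a)^{-1}$, where $a=x\bmod q^s$ and $s$ is such that $a\neq q^s-1$. By \eqref{morse}, this does not depend on $s$, and $z[1]=\psi(x)z[0]$ for all $(x,z)\in Z$ with $x\neq-1$.

By Proposition~\ref{factor}, composing $\Pi$ with $(x,z)\mapsto(x,z[0])$ identifies $(X,\mu,S)$ with $T_\psi$ on $\Z_q\times\hG$. The image of $\mu$ is invariant under right translations by the dense subgroup $G$, so it is the product of the Haar measures. An automorphism $\phi$ of $X$ preserves $\mu$, so it has the form given in (a).

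The profinite group $\hG$ is topologically finitely generated. Hence its open characteristic subgroups $K\neq\hG$ form a basis of neighbourhoods of $e$. For each such $K$, the map $\phi$ descends to $\Z_q\times\hG/K$.

Let $\theta_K$ be the primitive group substitution induced by $\theta$ on $\hG/K$. Since $\beta_0=\beta_1=e$, both $ee$ and some word $e\beta$ with $\beta\neq e$ occur in it. So every word $\theta_K^s(e)$ has two different right extensions, and $\theta_K$ is aperiodic. By recognizability \cite{Mo}, the odometer coordinate is a function of the sequence, so the system on $\Z_q\times\hG/K$ is isomorphic to that of $\theta_K$.

By (b), $\alpha$ is an integer and $\phi\circ S^{-\alpha}$ acts on each of these factors as a right translation. The translations are compatible as $K$ varies, so $\phi=S^\alpha\tau_h$ almost everywhere for a unique $h\in\hG$. As $\mu$ has full support in $X$, the homomorphism $\phi\mapsto(\alpha,h^{-1})$ is injective.
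\end{proof}

\begin{Cor}
For each $s\geq1$, there is a strictly ergodic subshift of polynomial complexity whose automorphism group is nilpotent of class exactly $s$.
\end{Cor}
\begin{proof}
Take $G=\UT_{s+1}(\Z)$. Then $\hG=\UT_{s+1}(\Z_q)$, and both groups have class $s$.
\end{proof}

\subsection{Comparison with earlier results}
Every finite group acts by automorphisms on the subshift of a group substitution \cite{HP,LM}, and free abelian groups of any finite rank act on Toeplitz subshifts \cite{DDMP2}. Proposition~\ref{whole} is the analogue, for an infinite group, of the description of the centralizer in \cite{LM}.

If expansiveness is not required, the problem is much easier, as the system $Z$ itself shows. In fact, every countable residually finite group embeds into the centralizer of a minimal homeomorphism of the Cantor set \cite{CP}. The content of Section~\ref{se4} lies in the passage to a finite alphabet.

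The closest constructions known to us are those of Hochman \cite{Ho} and of Callard and Salo \cite{CS}. The first uses a hierarchy of simulations to produce a single automorphism whose powers have sublinearly growing radius. The second gives an element which is distorted inside a finitely generated group of automorphisms of a full shift. Neither has to make the simulation respect a prescribed set of non-abelian relations. Here this is achieved by indexing the runs by nets in $G$.

Two questions are not settled here. First, our block codes are only shown to satisfy the relations of $G$ on $Y$, so we do not know whether the Heisenberg group embeds into the automorphism group of a full shift. Second, we have not tried to optimize the exponent in Proposition~\ref{complexity}. By \cite{CK,CFKP}, it must tend to infinity with the nilpotency class.

\begin{thebibliography}{99}
\small

\bibitem{AB} S.~Arora and B.~Barak, \emph{Computational Complexity: A Modern Approach}, Cambridge University Press, 2009.

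\bibitem{Be} C.~H.~Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop., 17 (1973), pp.~525--532.

\bibitem{BLR} M.~Boyle, D.~Lind and D.~Rudolph, \emph{The automorphism group of a shift of finite type}, Trans. Amer. Math. Soc., 306 (1988), pp.~71--114.

\bibitem{CS} A.~Callard and V.~Salo, \emph{Distortion element in the automorphism group of a full shift}, Ergodic Theory Dynam. Systems, 44 (2024), pp.~1757--1817.

\bibitem{CP} M.~I.~Cortez and S.~Petite, \emph{On the centralizers of minimal aperiodic actions on the Cantor set}, Discrete Contin. Dyn. Syst., 40 (2020), pp.~2891--2901.

\bibitem{CFKP} V.~Cyr, J.~Franks, B.~Kra and S.~Petite, \emph{Distortion and the automorphism group of a shift}, J. Mod. Dyn., 13 (2018), pp.~147--161.

\bibitem{CK} V.~Cyr and B.~Kra, \emph{The automorphism group of a minimal shift of stretched exponential growth}, J. Mod. Dyn., 10 (2016), pp.~483--495.

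\bibitem{DDMP1} S.~Donoso, F.~Durand, A.~Maass and S.~Petite, \emph{On automorphism groups of low complexity subshifts}, Ergodic Theory Dynam. Systems, 36 (2016), pp.~64--95.

\bibitem{DDMP2} S.~Donoso, F.~Durand, A.~Maass and S.~Petite, \emph{On automorphism groups of Toeplitz subshifts}, Discrete Anal., (2017), Paper No.~11.

\bibitem{DRS} B.~Durand, A.~Romashchenko and A.~Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci., 78 (2012), pp.~731--764.

\bibitem{FKLM} S.~Ferenczi, J.~Ku\l aga-Przymus, M.~Lema\'nczyk and C.~Mauduit, \emph{Substitutions and M\"obius disjointness}, arXiv:1507.01123.

\bibitem{Ga} P.~G\'acs, \emph{Reliable computation with cellular automata}, J. Comput. System Sci., 32 (1986), pp.~15--78.

\bibitem{Ho} M.~Hochman, \emph{Non-expansive directions for $\Z^2$ actions}, Ergodic Theory Dynam. Systems, 31 (2011), pp.~91--112.

\bibitem{HP} B.~Host and F.~Parreau, \emph{Homomorphismes entre syst\`emes dynamiques d\'efinis par substitutions}, Ergodic Theory Dynam. Systems, 9 (1989), pp.~469--477.

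\bibitem{KM} M.~I.~Kargapolov and Ju.~I.~Merzljakov, \emph{Fundamentals of the Theory of Groups}, Graduate Texts in Mathematics 62, Springer, 1979.

\bibitem{KR} K.~H.~Kim and F.~W.~Roush, \emph{On the automorphism groups of subshifts}, Pure Math. Appl. Ser. B, 1 (1990), pp.~203--230.

\bibitem{LM} M.~Lema\'nczyk and M.~K.~Mentzen, \emph{On metric properties of substitutions}, Compositio Math., 65 (1988), pp.~241--263.

\bibitem{Me} M.~K.~Mentzen, \emph{Ergodic properties of group extensions of dynamical systems with discrete spectra}, Studia Math., 101 (1991), pp.~19--31.

\bibitem{Mo} B.~Moss\'e, \emph{Puissances de mots et reconnaissabilit\'e des points fixes d'une substitution}, Theoret. Comput. Sci., 99 (1992), pp.~327--334.

\end{thebibliography}

\end{document}
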